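\documentclass[12pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{trm}{Theorem}[section]
\newtheorem{prop}[trm]{Proposition}
\newtheorem{lm}[trm]{Lemma}
\newtheorem{cor}[trm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{ex}{Example}[section]
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\Vol}{Vol}

\title[Siegel--Walfisz with coefficients of polynomial size]{A higher-dimensional Siegel--Walfisz theorem with coefficients of polynomial size}
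\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Bienvenu showed that the Green--Tao--Ziegler asymptotic for prime values of affine-linear forms, on a region of size $N$, survives when the linear coefficients grow like a power of $\log N$. We prove it for coefficients up to $N^{1/7-\eps}$, whatever the number of forms and variables, and up to $N^{1/5-\eps}$ for primitive forms. As an application we obtain a Linnik theorem, with an absolute exponent, for systems of finite complexity.

The proof uses the recently established zero-free half-plane for Dirichlet $L$-functions. It does not use the inverse theorem for the higher Gowers norms.
\end{abstract}
\maketitle

\section{Introduction}
For coprime integers $1\le b\le q$, the Siegel--Walfisz theorem gives
\begin{equation}\label{AP}
\sum_{n\le N}\Lambda(qn+b)\sim\frac{q}{\varphi(q)}N
\end{equation}
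as long as $q$ is at most a power of $\log N$. Moduli as large as a power of $N$ became accessible with the following result of a recent preprint.

\begin{trm}[{\cite[Theorem 1.1]{OAI}}]\label{QRH}
No Dirichlet $L$-function vanishes in the half-plane $\Re s>7/8$.
\end{trm}

A proof of the full Riemann hypothesis for these functions has since been announced (see \cite{Liu}), which extends \eqref{AP} to $q\le N^{1-\eps}$. We use only Theorem \ref{QRH}. Our subject is the analogue of \eqref{AP} for several forms.

\begin{dfn}
Let $\Psi=(\psi_1,\ldots,\psi_t):\Z^d\to\Z^t$ be a system of affine-linear forms. Write $\dot\psi_i$ for the linear part of $\psi_i$, and $|\dot\psi_i|$ for its largest coefficient in absolute value. The system has \emph{finite complexity} if the $\dot\psi_i$ are nonzero and pairwise non-proportional. Its \emph{local factors} are
\[
\beta_p=\E_{n\in(\Z/p\Z)^d}\prod_{i=1}^t\frac{p}{p-1}1_{p\nmid\psi_i(n)} .
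\]
It is \emph{admissible} if it has finite complexity and no $\beta_p$ vanishes. A form is \emph{primitive} if its linear coefficients have no common factor.
\end{dfn}

Green, Tao and Ziegler \cite{GT,MN,GTZ} found the asymptotic for $\sum_n\prod_i\Lambda(\psi_i(n))$ over a convex body in $[-N,N]^d$, for systems of finite complexity with bounded linear coefficients. Bienvenu \cite[Theorem 1.3]{B} allowed these coefficients to grow like a power of $\log N$. For bounded linear coefficients, Tao and Ter\"av\"ainen \cite{TT} made the error term quantitative, and Leng \cite{Leng} saved any power of $\log N$. Work on short intervals \cite{MSTT,MPPTW} permits constant terms polynomially larger than $N$.

Linear coefficients of polynomial size have been reached on average. Shao and Ter\"av\"ainen \cite[Theorem 2.7]{ST} treat the systems $\Psi(qn+a)$, with $\Psi$ bounded, for almost all $q\le N^{1/3-\eps}$; see also \cite{GrT} on random configurations. For individual systems, the results with such coefficients that we know of are those within reach of the circle method, for instance on Baker's problem \cite{CT}.

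We first record the behaviour of the local factors.

\begin{lm}\label{local}
Let $\Psi$ have finite complexity, with $|\dot\psi_i|\le L$, and suppose that no form vanishes identically modulo a prime. Then $\beta_p=1+O(1/p)$ for all $p$, and $\beta_p=1+O(p^{-2})$ for all but $O(\log 2L)$ primes. If $\Psi$ is admissible, then $\prod_p\beta_p\gg_{d,t}1$.
\end{lm}
\begin{proof}
Each event $p\mid\psi_i(n)$ has probability at most $1/p$. Choose a nonzero coefficient of each $\dot\psi_i$ and a nonzero $2\times2$ minor of each pair. If $p$ divides none of them, the events have probability $1/p$ and are pairwise independent, and we apply inclusion-exclusion. Finally $\beta_p\ge(1-t/p)(1-1/p)^{-t}=1-O(p^{-2})$, and $\beta_p\ge p^{-d}$ if $\beta_p\neq0$.
\end{proof}

Here are our main results.

\begin{trm}\label{main}
Let $d,t\ge1$, $\eps>0$ and $1\le L\le N^{1/7-\eps}$. Let $\Psi:\Z^d\to\Z^t$ have finite complexity, with $|\dot\psi_i|\le L$. Let $K\subset\R^d$ be a convex body which contains a ball of radius $N$, and on which $0\le\psi_i\le LN$ for all $i$. Then
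\[
\sum_{n\in K\cap\Z^d}\prod_{i=1}^t\Lambda(\psi_i(n))=\Vol(K)\Big(\prod_p\beta_p+O_{d,t,\eps}\big(e^{-\sqrt{\log N}}\big)\Big).
\]
\end{trm}

\begin{trm}\label{prim}
Let $d,t\ge1$, $\eps>0$ and $1\le L\le N^{1/5-\eps}$. Let $\Psi:\Z^d\to\Z^t$ have finite complexity and consist of primitive forms, with $|\dot\psi_i|\le L$ and $|\psi_i(0)|\le|\dot\psi_i|N$. Let $K\subset[-N,N]^d$ be a convex body on which the forms are nonnegative. Then
\[
\sum_{n\in K\cap\Z^d}\prod_{i=1}^t\Lambda(\psi_i(n))=\Vol(K)\prod_p\beta_p+O_{d,t,\eps}\big(N^de^{-\sqrt{\log N}}\big).
\]
\end{trm}

A convex body in $[-N,N]^d$ of volume $\gg N^d\log^{-A}N$ contains a ball of radius $\gg N\log^{-A}N$. So Theorem \ref{main} contains Bienvenu's theorem, in the additive form asked for in \cite{B}. Some input like Theorem \ref{QRH} is unavoidable, since the case $t=1$ excludes Landau--Siegel zeros.

\begin{ex}
Theorem \ref{prim} counts the pairs $n,m\le N$ for which $n+q_1m,\ldots,n+q_tm$ are all prime, for any distinct $0\le q_i\le N^{1/5-\eps}$. In \cite{B} this is done for $q_i=\lfloor\log^iN\rfloor$.
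\end{ex}
\begin{ex}
Applied to the forms $q(n+im)+b$, Theorem \ref{main} counts $t$-term progressions of primes in any reduced class, to every modulus $q\le N^{1/7-\eps}$.
\end{ex}

In view of \eqref{AP}, the natural target is $L\le N^{1-\eps}$. We do not reach it. Our bilinear estimate needs both variables to exceed $L^2$, and a product of three variables of equal size then stops the method at $N^{1/5}$. The further loss in Theorem \ref{main} pays for confining a form to one residue class or to a short interval.

The point of the theorems is that the exponents do not depend on $t$. The Cauchy--Schwarz inequality leads to a box norm along progressions whose differences $D_j$ are minors of the system. To pass to an ordinary Gowers norm one needs a common multiple of the $D_j$, which for large $t$ far exceeds the primes being counted. By that route even a power saving for Gowers norms would give an exponent tending to $0$ as $t$ grows. The difficulty is real, because a product of characters to the moduli $D_j$ can have large box norm.

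We treat the box norm directly. Its dual functions are well distributed in all classes to most large moduli (Section \ref{secI}). It follows that a large bilinear sum produces an approximate eigenfunction of the dilations $n\mapsto pn$ (Section \ref{seceig}). We extend this eigenfunction to a scale at which $\prod_jD_j$ is negligible (Section \ref{secraise}), and there identify it with a character (Section \ref{sectop}).

The idea of passing to a larger scale comes from Walsh's work on Fourier uniformity \cite{W}; see also \cite{MRSTT}. Lemma \ref{concat} is a concatenation result in the sense of Tao and Ziegler \cite{TZ}. Lemma \ref{lower} is a degree lowering in the sense of Peluse and Prendiville \cite{PP}, and the duality step in Section \ref{secI} is their device, called stashing by Manners \cite{Ma}. The comparison with a sifted model follows \cite{TT}.

\medskip
\textbf{Asymptotic notation.} The asymptotic parameter is $N$, and all scales, coefficients and moduli are at most $N^{O(1)}$. Implied constants, and the varying constant $c>0$, may depend on the fixed parameters. We write $[H]=\Z\cap[-H,H]$ and
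\[
z=\exp\big(\sqrt{\log N}\,(\log\log N)^{1/4}\big).
\]
A quantity is \emph{small} if it is $O(z^{-c})$, \emph{tame} if its modulus is at most $z^{o(1)}$, and \emph{large} if its inverse is tame. A function is tame if its supremum is. Statements concern arbitrary sequences of data with $N\to\infty$, and so are uniform. A quantity that is not small is large along a subsequence, to which we pass. We write $X\approx Y$ if $X-Y$ is small. For functions, and for quantities depending on random parameters, this is meant in mean square. \emph{Most} means all but a small proportion.

An integer is \emph{rough} if it has no prime factor $p\le z$. Let $r$ be the indicator of these integers, $\varrho=\prod_{p\le z}(1-1/p)$ and $\Lambda_z=r/\varrho$. A rough integer has $o(\log z)$ prime factors, hence a tame number of divisors.

A \emph{character} is a function $\chi(n)=\chi_0(n)n^{i\tau}$, where $\chi_0$ is a Dirichlet character, and the modulus and $|\tau|$ are at most $N^{O(1)}$. By the usual contour integration, Theorem \ref{QRH} gives
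\begin{equation}\label{PNT}
\begin{split}
\sum_{n\le u}\mu(n)\chi(n)&\ll u^{9/10}N^{o(1)},\\
\sum_{n\le u}\Lambda(n)\chi(n)&=1_{\chi_0\text{ principal}}\frac{u^{1+i\tau}}{1+i\tau}+O(u^{9/10}N^{o(1)}).
\end{split}
\end{equation}

\section{First reductions}
We need Brun's pure sieve. Take $O(1)$ forms $\psi_i$, none vanishing identically modulo a prime $p\le z$. Let $\delta(e)$ be the density of the $m$ with $e\mid\prod_i\psi_i(m)$, so that $\delta(p)\ll1/p$. Put $k_0=\lceil100\log z/\log\log N\rceil$. With $e$ running over the divisors of $\prod_{p\le z}p$ that divide $\prod_i\psi_i(m)$, we have
\begin{equation}\label{brun}
\Big|\prod_ir(\psi_i(m))-\sum_{\omega(e)<k_0}\mu(e)\Big|\le\sum_{\omega(e)=k_0}1 .
\end{equation}
Here $e\le z^{k_0}=N^{o(1)}$. So on a box $\Omega$ with sides at least $N^c$, the right-hand side has mean
\[
\ll\frac{1}{k_0!}\Big(\sum_{p\le z}\delta(p)\Big)^{k_0}+N^{-c}\ll z^{-10}.
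\]
The same holds on a residue class to a rough modulus with $N^c$ terms in each direction. In particular
\begin{equation}\label{fund}
\E_{m\in\Omega}\prod_ir(\psi_i(m))=\prod_{p\le z}(1-\delta(p))+O(z^{-10}).
\end{equation}

Let $\eta>0$ be sufficiently small in terms of $\eps$, and let $M=\lfloor N^{1-\eta}\rfloor$. Tile $\R^d$ with cubes of side $M$, and retain those which lie in $K$ at distance at least $dM$ from its boundary. By convexity, the volume and the number of lattice points discarded are $O(N^{-\eta}\Vol K)$ in Theorem \ref{main}, and $O(N^{d-\eta})$ in Theorem \ref{prim}. Since $\psi_i\ge0$ on $K$, its values on a retained cube $\Omega$ lie in an interval $[x_i,2x_i]$ with $|\dot\psi_i|M\le x_i\ll LN$.

If a form vanishes identically modulo a prime, then $\prod_p\beta_p=0$, and only $O(\log N)$ values of that form contribute to the sum. Both theorems are then trivial, so we exclude this case. Now \eqref{fund} and Lemma \ref{local} give
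\[
\E_{n\in\Omega}\prod_i\Lambda_z(\psi_i(n))\approx\prod_p\beta_p,
\]
and this product is tame. Small quantities are $O(e^{-\sqrt{\log N}})$. Replacing $\Lambda$ by $\Lambda_z$ one form at a time, we are left with the following statement.

\begin{prop}\label{cubes}
Fix $i$, let $f=\Lambda-\Lambda_z$, and let $f_j$ be tame for $j\ne i$. Put
\[
S(\Omega)=\E_{n\in\Omega}f(\psi_i(n))\prod_{j\ne i}f_j(\psi_j(n)).
\]
Under the hypotheses of Theorem \ref{main}, $S(\Omega)$ is small for every retained cube. Under those of Theorem \ref{prim}, $(M/N)^d\sum_\Omega|S(\Omega)|$ is small.
\end{prop}

\section{Reduction to a box norm estimate}
\subsection{Box norms and their duals}
Let $\Omega\subset\Z^d$ be a box, translated so as to be centred at the origin, and write $O(\Omega)$ for a bounded dilate of it. For functions supported in $O(\Omega)$, put $\ip fg=|\Omega|^{-1}\sum f\bar g$ and $\|f\|_2^2=\ip ff$.

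Let $\bP=(P_1,\ldots,P_k)$ be a list of nonempty subsets of $O(\Omega)$. Choose $h_j^0,h_j^1$ independently and uniformly in $P_j$, and put $h^\omega=\sum_jh_j^{\omega_j}$ for $\omega\in\{0,1\}^k$. With $\cC$ denoting conjugation, define
\[
\Xi_f(n)=\E_h\prod_\omega\cC^{|\omega|}f(n+h^\omega)\ge0,\qquad
\cD f(n)=\E_h\prod_{\omega\ne\mathbf0}\cC^{|\omega|+1}f(n+h^\omega-h^{\mathbf0}).
\]
The \emph{box norm} is given by $\|f\|_\bP^{2^k}=|\Omega|^{-1}\sum_n\Xi_f(n)=\ip f{\cD f}$. By the Cauchy--Schwarz inequality (see \cite[Appendix B]{GT}), it can only increase, up to a constant, when a set is added to the list. Moreover
\begin{equation}\label{GCS}
|\ip g{\cD f}|\le\|g\|_\bP\|f\|_\bP^{2^k-1},\qquad|\ip g{f_1\cdots f_k}|\ll\|g\|_\bP,
\end{equation}
whenever each $f_j$ is $1$-bounded and invariant under translation by $P_j$.

A \emph{direction} is a set $P=\{\sum_iy_iv_i:y_i\in[H_i]\}$, where $v_1,\ldots,v_d\in\Z^d$ are linearly independent. Its \emph{width} is $\min_iH_i$. Requiring $a\mid y_i$ for all $i$ gives a direction $P^{(a)}$. If $k\ge2$ and $P'\subset P_k$ are directions, then
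\begin{equation}\label{mono}
\|f\|_\bP^{2^k}\ll\|f\|_{P_1,\ldots,P_{k-1},P'}^{2^k}\le(|P_k|/|P'|)^2\|f\|_\bP^{2^k}.
\end{equation}
Indeed $\|f\|_\bP^{2^k}$ is an average over $h_k^0,h_k^1$ of nonnegative terms, so it is monotone in the measure placed on $P_k$. The uniform measure on $P_k$ is at most $O(1)$ times the convolution of those on $P_k+P_k$ and $P'$, and convolving can only decrease the norm.

\begin{dfn}
Let $\cS(\emptyset)$ consist of the averages of functions $m\mapsto\lambda e(\xi\cdot m)$ on $\Z^d$ with $|\lambda|\le1$. For directions $P_1,\ldots,P_s$, let $\cS(P_1,\ldots,P_s)$ consist of the averages of functions
\begin{equation}\label{gen}
m\mapsto\E_{y\in P_s}f(m+y)F_y(m),\qquad|f|\le1,\quad F_y\in\cS(P_1,\ldots,P_{s-1}).
\end{equation}
\end{dfn}

These classes are stable under translation and conjugation. The indicator of a box lies in $(\log N)^{O(1)}\cS(\emptyset)$.

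\begin{lm}\label{closure}
\begin{enumerate}
\item[(i)] We have $\cS(\bP)\cS(\bP')\subset\cS(\bP,\bP')$ and $\cS(\bP)\cS(\bP)\subset O(1)\cS(\bP)$.
\item[(ii)] Let $\psi:\Z^{d'}\to\Z^d$ be affine. Suppose each $\dot\psi(P_j')$ lies in the direction obtained from $P_j$ by multiplying the $H_i$ by $O(1)$. Then $\cS(\bP)\circ\psi\subset O(1)\cS(\bP')$.
\item[(iii)] If $|f|\le1$, then $\cD_\bP f\in\cS(\bP)$. If also $f$ is supported in $O(\Omega)$, then $\cD_{\Omega,\Omega,\bP}f\in O(1)\cS(\bP)$.
\item[(iv)] If $F\in\cS(\bP)$, all directions lie in $O(\Omega)$ and $g$ is supported there, then $|\ip gF|\ll\|g\|_{P,P,\bP}$ for any direction $P\subset O(\Omega)$.
\end{enumerate}
\end{lm}
\begin{proof}
Each part is an induction on the length of the list.

(i) The first claim is immediate. For the second, multiply two expressions \eqref{gen} and write $y'=y+v$ with $v\in P_s+P_s$. For fixed $v$ we obtain \eqref{gen} with $f\cdot f'(\cdot+v)$ and $1_{P_s}(y+v)F_yF'_{y+v}$.

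(ii) An average over $y\in P_s$ is $O(1)$ times an average over $y=v+\dot\psi(y')$, weighted by $1_{P_s}(y)$. Here $y'\in P_s'$, and $v$ ranges over a bounded enlargement of $P_s$. Fix $v$.

(iii) With $u=h_s^1-h_s^0$, we have $\cD f(n)=\E_uf(n+u)\,\cD'(f\cdot\bar f(\cdot+u))(n)$, where $\cD'$ refers to the shorter list. For the base case of the second claim, the law of $h^1-h^0$ on $\Omega-\Omega$ is $|\Omega|^{-1}$ times an average of exponentials. So $\cD_{\Omega,\Omega}f$ is $|\Omega|^{-2}$ times an average of modulated triple convolutions. Their Fourier transforms have $L^1$ norm $O(|\Omega|^2)$ by Parseval.

(iv) The norm $\|\cdot\|_{P,P}$ is invariant under modulation, which gives the base case. For the step, $\E_{y\in P_s}\|g\bar f(\cdot+y)\|_{P,P,P_1,\ldots,P_{s-1}}\ll\|g\|_{P,P,\bP}$, by H\"older and one application of Cauchy--Schwarz.
\end{proof}

\subsection{A one-dimensional statement}
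\begin{prop}\label{oned}
Let $N^{1/2}\le x\le N^2$. Let $I\subset[x,2x]$ be a progression of difference $q$ whose terms are coprime to $q$. Let $s\ge1$, and let $D_1,\ldots,D_s$ be positive multiples of $q$ with $D_jH\le q|I|/z$. Suppose that either
\begin{enumerate}
\item[(a)] $q|I|\ll x/z$, $|I|\ge x^{7/8}$ and $H\ge x^{3/4+\eta}$; or
\item[(b)] $I=\Z\cap[x,2x]$ and $H\ge x^{2/3+\eta}$.
\end{enumerate}
Then $\E_{n\in I}(\Lambda-\Lambda_z)(n)F(n)$ is small for every $F\in\cS(D_1[H],\ldots,D_s[H])$.
\end{prop}

The progression is nearly invariant under the directions. So taking $F$ to be a multiple of $\overline{\cD f}$, with $f=\Lambda-\Lambda_z$, shows that $\E_{n\in I}\Xi_f(n)$ is small.

\begin{proof}[Proof that Proposition \ref{oned} implies Proposition \ref{cubes}]
For $j\ne i$, a nonzero minor provides $v_j\in\Z^d$ with two coordinates of size at most $L$ and the others zero, such that $\dot\psi_j(v_j)=0\ne\dot\psi_i(v_j)$. Let $v_i$ be a coordinate vector with $\dot\psi_i(v_i)\ne0$. Put $D_j=|\dot\psi_i(v_j)|\le2L|\dot\psi_i|$ and $H=M/(Lz^2)$. Applying \eqref{GCS} with the sets $v_j[H]$ gives
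\[
|S(\Omega)|^{2^t}\le z^{o(1)}\E_{n\in\Omega}\Xi_f(\psi_i(n))+O(z^{-c}),
\]
where $\Xi_f$ refers to the directions $D_j[H]$.

Let $q$ be the greatest common divisor of the coefficients of $\dot\psi_i$. For $Y\ge L$, every multiple of $q$ of size at most $|\dot\psi_i|Y$ equals $\dot\psi_i(v)$ for some $v=O(Y)$. So, up to a small error, we may average $\Xi_f$ over the progressions $\psi_i(n)+q[2|\dot\psi_i|M/(qz)]$. For $L\le N^{1/7-\eps}$ these satisfy (a), because $x\ll LN$.

In Theorem \ref{prim} we have $q=1$. The same observation shows that $\psi_i$ takes each value $O(N^{d-1}/|\dot\psi_i|)$ times on $[-N,N]^d$. As $\Xi_f\ge0$, it suffices to bound the mean of $\Xi_f$ on $[1,O(|\dot\psi_i|N)]$. Discard the part below $|\dot\psi_i|N/z$ and cover the rest by dyadic intervals. For $L\le N^{1/5-\eps}$ these satisfy (b).
\end{proof}

\section{Reduction to type I and type II estimates}
For a function $F$ on a box $\Omega$, put
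\[
\Delta_a(F)=\max_u\big|\E_{m\in\Omega,\ m\equiv u\ (a)}F(m)-\E_{m\in\Omega}F(m)\big|.
\]
In the next two statements $\eta>0$ is arbitrary.

\begin{prop}\label{typeI}
Suppose that the sides of $\Omega$, and the widths of the directions $P_j\subset O(\Omega)$, are at least $H\ge N^\eta$. Let $z\le w\le A\le H^{1-\eta}$. Let $a\asymp A$ be a random integer with no prime factor $p\le w$, taking each value with probability at most $w^{o(1)}/A$. If $F\in w^{o(1)}\cS(\bP)$ is tame, then $\E_a\Delta_a\big(F\prod_ir(\psi_i)\big)$ is small, for any $O(1)$ affine-linear forms $\psi_i$.
\end{prop}

\begin{prop}\label{typeII}
Let $T\ge N^\eta$, $TN^\eta\le A,B\le N^2$ and $1\le D_j\le T/z$. Let $\alpha,\beta$ be tame and supported on $a\asymp A$ and $b\asymp B$ respectively. Suppose that $\alpha$ is supported on rough integers, and that
\begin{equation}\label{unif}
\sum_{a\le u}\alpha(a)\chi(a)\ll Az^{-3}\qquad\text{for all $u$ and all characters $\chi$.}
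\end{equation}
Then $(AB)^{-1}\sum_{a,b}\alpha(a)\beta(b)F(ab)$ is small for every $F\in\cS(D_1[AB/T],\ldots,D_s[AB/T])$.
\end{prop}

\begin{proof}[Proof that these imply Proposition \ref{oned}]
We apply them with a smaller $\eta$. Put $\nu=4$ in case (a) and $\nu=3$ in case (b). By Lemma \ref{closure}(ii) we may shrink $H$ to $x^{1-1/\nu+\eta}$. Let $T=x/H$. We may replace $\Lambda$ by $r\Lambda$. For $n\le2x$, Heath-Brown's identity \cite{HB} gives
\[
r\Lambda=\sum_{j=1}^\nu(-1)^{j-1}\binom\nu j(r\mu1_{[1,U]})^{*j}*(r\log)*r^{*(j-1)},\qquad U=(2x)^{1/\nu}.
\]
A smooth dyadic partition of each variable leaves $(\log N)^{O(1)}$ tame convolutions. Call one of type I if a factor coming from $r$ or $r\log$ has size at least $x^{1/\nu-\eta/2}$, and of type II otherwise.

\emph{Type II terms.} All factors have size $O(x^{1/\nu})$, and some M\"obius factor, which we mark, has size $\gg x^{\eta/2}$. Any convolution of factors that includes the marked one satisfies \eqref{unif}. By partial summation, this follows from
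\[
\sum_{n\le u}r(n)\mu(n)\chi(n)\ll uz^{-4}\qquad(u\ge N^c).
\]
To prove this bound, write $r\mu$ as the convolution of $\mu$ with the indicator of the $z$-smooth numbers $m$. For $m\le\sqrt u$ use \eqref{PNT}. With $\sigma=\log\log N/(4\log z)$, the other $m$ contribute at most $u^{1-\sigma/2}\prod_{p\le z}(1-p^{\sigma-1})^{-1}\ll uz^{-4}$.

In case (b), group the factors greedily into two blocks of size $\gg x^{1/3}$. Absorb $1_I$ into $F$ and apply Proposition \ref{typeII}.

In case (a), first remove a block $\beta$ of unmarked factors, of size $B$ with $x^{1/8}\le B\ll x^{1/4}$. The remainder $\alpha$ has size $A\gg x^{3/4}$, so it splits greedily as $\alpha_1*\alpha_2$ with both sizes $\gg x^{1/4}$. For $b$ coprime to $q$, the set $I_b=\{a:ab\in I\}$ is a progression of difference $q$ and length $\asymp|I|/B$. Let $\bP$ consist of the $D_j[H/B]$ and two copies of $q[H/B]$. Parts (ii) and (iv) of Lemma \ref{closure} give
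\[
|\E_{a\in I_b}\alpha(a)F(ab)|^{2^{s+2}}\ll\E_{a\in I_b}\Xi_\alpha(a)+z^{-c}.
\]
Each $a$ lies in $O(1+|I|/A)=O(|I|/A)$ of the $I_b$. So the average over $b$ of the main term is $O(\|\alpha\|_\bP^{2^{s+2}})$. But $\|\alpha\|_\bP^{2^{s+2}}=\ip{\alpha_1*\alpha_2}{\cD\alpha}$ is small, by Lemma \ref{closure}(iii) and Proposition \ref{typeII}.

\emph{Type I terms.} In case (b), cut $I$ into pieces of length $x/z$. In both cases we may thus assume $I\subset[x',x'+O(x/z)]$. A type I term is $\lambda*(rW)$, where $\lambda$ is tame and supported on rough $a\ll H^{1-\eta/3}$, and $|W(u)|+|uW'(u)|\ll\log N$. On $I$ it equals $r(n)\sum_{a\mid n}\lambda(a)W(x'/a)$ up to a small error. The rough $a$ not coprime to $q$ have small reciprocal sum. For the others, Proposition \ref{typeI} with $w=z$ gives
\[
\E_I(\lambda*(rW))F\approx\Big(\sum_a\frac{\lambda(a)W(x'/a)}a\Big)\E_IrF .
\]
So the type I terms together contribute $\kappa(x')\E_IrF$, where $\kappa(x')$ is tame and does not depend on $I$ or $F$. Now take $F=1$ and $I=\Z\cap[x',x'+x/z]$. The type II terms are small by \eqref{unif}, so \eqref{PNT} and \eqref{fund} give $\kappa(x')\approx1/\varrho$. This completes the reduction.
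\end{proof}

\section{The type I estimate}\label{secI}
We begin by showing that a box norm is not increased by dilating all its directions by a typical integer.

\begin{lm}\label{concat}
Let $k\ge2$, and let $P_1,\ldots,P_k\subset O(\Omega)$ be directions of width at least $H$. Let $f$ be $1$-bounded and supported in $O(\Omega)$, and put $\kappa(a)=\|f\|^{2^k}_{P_1^{(a)},\ldots,P_k^{(a)}}$. For $A\le H^{1-\eta}$ we have
\[
\E_{a\le A}\kappa(a)\ll\kappa(1)^c+A^{-c}.
\]
\end{lm}
\begin{proof}
Let $R$ be a sufficiently small fixed power of $A$, and let $p$ be a uniform random prime in $[R,2R]$.

\emph{Step 1: for $a\le A$ we have $\E_p|\kappa(ap)-\kappa(a)|\ll R^{-c}$.} Replacing $P_j$ by $P_j^{(a)}$, we may take $a=1$, with widths at least $H'=A^\eta$. We dilate one direction at a time. Let $\sA$ and $\sA_p$ denote averaging over translates by $P_j$ and $P_j^{(p)}$. Replacing $P_j$ by $P_j^{(p)}$ changes the $2^k$-th power of the norm by
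\[
\E_h\ip{f_h}{\phi_p},\qquad\phi_p=(\sA_p^2-\sA^2)f_h .
\]
Here $h$ ranges over the other $k-1$ directions, and $f_h(n)=\prod_\omega\cC^{|\omega|}f(n+h^\omega)$.

In the directions already dilated, write the coordinates of $h$ as $p$ times integers. Their ranges can be made independent of $p$ at the cost of bounded weights, which we absorb into $\phi_p$ together with the sign of the change. Fix these integers and the other coordinates of $h$. Then $f_h(n)=\prod_\omega f_\omega(n+p\ell_\omega)$, with $R\ell_\omega\in O(\Omega)$ and with $f_\omega,\ell_\omega$ independent of $p$.

Apply \eqref{GCS} in the variables $(p,n)$, with the sets $\{(u,-u\ell_\omega):u\in[R]\}$. Up to a power and a factor $(\log R)^{O(1)}$, it suffices to bound the mean of
\begin{equation}\label{crt}
|\Omega|^{-1}\Big|\sum_n\prod_\theta\cC^{|\theta|}\phi_{p_\theta}(n+t_\theta)\Big| ,
\end{equation}
where $\theta$ runs over a discrete cube, the $t_\theta$ are shifts, and the $p_\theta$ form a random additive cube. Only cubes of primes contribute, and those with a repeated vertex have probability $O(1/R)$.

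Suppose the $p_\theta$ are distinct, with product $M$. Average $n$ over its translates by $\sum_iy_iv_i$ with $1\le y_i\le M$, where the $v_i$ generate $P_j$. Up to $O(M/H')$, the factor $\phi_{p_\theta}$ is a function of $y$ modulo $p_\theta$ with mean zero. By the Chinese remainder theorem, \eqref{crt} is $O(M/H')=O(1/R)$.

\emph{Step 2: with $\nu(a)=\E_p(p1_{p\mid a}-1)$, we have $\sum_{A/2<a\le A}\nu(a)\kappa(a)\ll AR^{-c}$.} Note that $\nu\ll\log R$. For $a$ in an interval $J$ of length $A/R$, we may freeze the ranges $[H_i/a]$ with error $O(1/R)$. Then $\kappa(a)$ is an average of expressions $|\Omega|^{-1}\sum_n\prod_\omega f_\omega(n+a\ell_\omega)$. By \eqref{GCS}, with $u\in[|J|]$ this time, it suffices to bound
\[
\E_u\Big||J|^{-1}\sum_a\prod_\theta(\nu1_J)(a+u^\theta)\Big| .
\]
Expand each $\nu$ and fix the primes. With a negligible error, the mean over $a$ factors over the distinct primes, and it vanishes if some prime occurs only once. A prime occurring $b\ge2$ times contributes $O(1)$, or $O(R^{b-1})$ if two of its shifts are congruent. On average over $u$ this is $O(R^{b-2})$. Such a coincidence of primes has probability $O((R/\log R)^{1-b})$. The total is $O(R^{-1}(\log R)^{O(1)})$.

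\emph{Step 3.} Put $S(A)=A^{-1}\sum_{A/2<a\le A}\kappa(a)$. Step 2 and then Step 1 give
\[
S(A)=\E_p\frac pA\sum_{A/2p<a\le A/p}\kappa(pa)+O(R^{-c})=\E_pS(A/p)+O(A^{-c}).
\]
Iterate until the argument falls below a parameter $A_0\le A$. The errors sum to $O(A_0^{-c})$, and $\kappa(a)\ll a^{O(1)}\kappa(1)$ by \eqref{mono}. Hence $S(A)\ll A_0^{O(1)}\kappa(1)+A_0^{-c}$. Optimise $A_0$ and sum dyadically.
\end{proof}

\begin{proof}[Proof of Proposition \ref{typeI}]
It suffices to show that
\begin{equation}\label{BV}
\frac1A\sum_{a\le A,\ p\mid a\Rightarrow p>w}\Delta_a(F)\ll(\log N)^{O(1)}w^{-c}\qquad\text{for }F\in\cS(P_1,\ldots,P_s).
\end{equation}
Indeed, unless it vanishes identically, $\prod_ir(\psi_i)$ may be replaced by the sum in \eqref{brun}. The term $e$ is supported on a proportion $\delta(e)$ of the classes modulo $e$. On each of them $F$ is of the same kind, with widths $H/e$, by Lemma \ref{closure}(ii). Each contains its share of every class modulo $a$, up to a factor $1+O(ae/H)$. Finally $\sum_e\delta(e)\ll(\log N)^{O(1)}$.

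We prove \eqref{BV} by induction on $s$. As $\Delta_a$ is a seminorm, we need only consider the functions generating $\cS(\bP)$.

Let $s=0$ and $F(m)=e(\xi\cdot m)$. Put $\delta=w^{-\eta/10}$, so that $A/H\le\delta^{10}$. If $\|\xi_i\|_{\R/\Z}\le\delta/A$ for all $i$, then $\Delta_a(F)\ll\delta$. Otherwise fix $i$ for which this fails. Then $\Delta_a(F)\ll\delta$ unless $\|a\xi_i\|_{\R/\Z}\le\delta^3$. Choose a reduced fraction with $q\le2A$ and $|\xi_i-b/q|\le1/(2Aq)$. If $q\nmid a$, then $\|a\xi_i\|_{\R/\Z}\ge\|ab/q\|_{\R/\Z}/2$, so there are $O(\delta^3A)$ such exceptions. If $1<q\mid a$, then $q>w$, giving at most $A/w$ exceptions. If $q=1$, an exception has $a\le\delta^2A$.

Now let $s\ge1$. Fix the $F_y$ in \eqref{gen}, call that function $F^f$, and let $\cN(f)$ be the left-hand side of \eqref{BV} for $F^f$. We omit the $a$ that are not coprime to the determinant of the generators of $P_s$; they contribute $O(\log N/w)$. For the other $a$, the elements of $P_s$ lie in any class modulo $a$ with probability $O(a^{-d})$. We may assume that $f$ is supported in $O(\Omega)$. Let $\bP'=(\Omega,\Omega,P_1,\ldots,P_{s-1})$.

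Absorb $1_\Omega$ into $F_y$, and apply Lemma \ref{closure}(ii) and (iv) on a class modulo $a$. This bounds the mean of $f(m+y)F_y(m)$ over $m\equiv u$ by the norm of $f$ on the class $u+y$, along the dilates of $\bP'$. Averaging over $y$ gives
\[
\Delta_a(F^f)\ll(\log N)^{O(1)}(\kappa(a)+\kappa(1))^c,
\]
where $\kappa$ refers to $\bP'$. By Lemma \ref{concat}, for every bounded $f$,
\begin{equation}\label{control}
\cN(f)\ll(\log N)^{O(1)}(\|f\|_{\bP'}^c+A^{-c}).
\end{equation}

Fix the classes and signs that realise $\cN(f)$. This gives a function $\Phi$ on $O(\Omega)$ with $\cN(f)=\ip f\Phi$ and $|\ip g\Phi|\le\cN(g)$ for all $g$. By the distribution of $P_s$ modulo $a$, the function $\Phi$ is bounded. Now $F^{\cD_{\bP'}\Phi}\in O(1)\cS(P_1,\ldots,P_{s-1})$, by Lemma \ref{closure}(i) and (iii). So the induction hypothesis gives
\[
\|\Phi\|_{\bP'}^{2^{s+1}}=\ip{\cD_{\bP'}\Phi}\Phi\le\cN(\cD_{\bP'}\Phi)\ll(\log N)^{O(1)}w^{-c}.
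\]
Finally $\cN(f)^2\ll\|\Phi\|_2^2\le\cN(\Phi)$, and we apply \eqref{control} to $\Phi$.
\end{proof}

\section{An eigenfunction of the dilations}\label{seceig}
It remains to prove Proposition \ref{typeII}. From now on we assume that the sum there is large, and we seek a contradiction. Put
\[
k=s+2,\qquad R=N^{\eta/(2^k+20)},\qquad Q_0=D_1\cdots D_s .
\]
Let $\cP_i$ be the set of primes in $[Re^{i/z},Re^{(i+1)/z})$ not dividing $Q_0$. For $0\le i\ll z$ it has $\asymp R/(z\log R)$ elements, by \eqref{PNT}. Put $V_af(m)=f(am)$ and $U_pf(n)=R1_{p\mid n}f(n/p)$. A function \emph{at scale $y$} is one supported on $n\asymp y$, and its inner products are normalised by $y$.

\begin{dfn}
A tame function at scale $y$ is \emph{structured} if it is uniformly within a small error of an element of $N^{o(1)}\cS(\bP)$, where $\bP$ consists of $O(1)$ directions $D[y/T]$ with $D\le T$. A function is \emph{regular} if it is $G$ or $rG$ with $G$ structured. A \emph{dilation} is a random product $a$ of $O(1)$ primes $\asymp R$, confined to an interval of relative length $O(1/z)$, and taking each value with probability at most $N^{o(1)}/a$.
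\end{dfn}

Products of regular functions are regular. For rough $a$, the map $V_a$ takes regular functions at scale $y$ to regular functions at scale $y/a$.

\subsection{Commutation with dilations}
\begin{lm}\label{commute}
Let $\Phi(n,h)=\prod_ig_i(n+\ell_i(h))$ be a product of $O(1)$ regular functions at scale $y$, the $\ell_i$ being linear forms. Let $\Omega$ be a box whose side in the variable $n$ is $\asymp y$, and on which $\ell_i=O(y)$. Let $a$ be a dilation, and suppose that $y/T$ and all sides of $\Omega$ are at least $R^{2^k}a^2$. Then $\Delta_a(\Phi)\approx0$. Moreover, if the variables are split as $(m',m'')$, then
\begin{equation}\label{comm}
\E_{m''}\Phi(m',m'')\approx\E_{m''\equiv0\ (a)}\Phi(m',m'')
\end{equation}
in mean square over $a$ and over the multiples $m'$ of $a$.

For $m'=n$, formula \eqref{comm} also holds with $g_i=U_{p_i}g_i'$. Here the $g_i'$ are regular at scale $y/R$, the $p_i\in\cP_0$ are fewer than $2^k$ distinct primes, and $\ell_i$ is nonzero modulo $p_i$.
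\end{lm}
\begin{proof}
A direction $D[y/T]$ of $g_i$ pulls back to the direction generated by $(D,0)$ and the vectors $(-\ell_i(e_j),e_j)$. We give the first generator the range $[y/T]$, and the others the sides of $\Omega$. By Lemma \ref{closure}(i) and (ii), Proposition \ref{typeI} applies to $\Phi$ with $w=R/2$.

It applies equally to $\Theta=\Phi(m',m'')\bar\Phi(m',m''')$. Expand the square in \eqref{comm}. Each term is an average of $\Theta$ over a union of classes modulo $a$, so it lies within $\Delta_a(\Theta)$ of the mean of $\Theta$. These means cancel.

For the last claim let $M=\prod_ip_i$, which is coprime to most $a$. The function $\Theta$ vanishes outside a proportion $M^{-2}$ of the classes modulo $M$. On each remaining class it is $O(M^2)$ times a product of regular functions of forms $(M/p_i)(n+\ell_i(h))+O(y)$. The same argument applies there, with widths divided by $M$.
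\end{proof}

In particular, for regular $g$ and $g'$,
\begin{equation}\label{isom}
\ip{V_ag}{V_ag'}\approx\ip g{g'},\qquad\|V_ag\|_{\bP/a}\approx\|g\|_\bP ,
\end{equation}
where $\bP/a$ is the list $\bP$ with its widths divided by $a$. The size conditions of the lemma will always hold. In this section and the next, this is because $a\ll R^2$ and $y/T\gg R^{2^k+18}$. In Section \ref{sectop} it is because the scale is large.

\subsection{Pure functions}
Let $l_0$ be a constant, depending only on $s$ and $\eta$, to be fixed in Section \ref{sectop}. We consider two random pairs $(a,a')$. In the first, $a=p$ and $a'=p'$ are independent and uniform in $\cP_0$. For the second, choose integers $i,j$ uniformly in $[0,l_0z)$, and then
\[
p_1\in\cP_i,\qquad p_2\in\cP_j,\qquad p_3\in\cP_0,\qquad p_4\in\cP_{i+j}
\]
uniformly; put $a=p_1p_2$ and $a'=p_3p_4$. In both cases $a/a'=1+O(1/z)$. Given $i$ and $j$, both $a$ and $a'$ are dilations.

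\begin{dfn}
Given unimodular functions $\gamma(p)$ and $\lambda(p_1,\ldots,p_4)$, a regular function $g$ is \emph{pure} if
\begin{equation}\label{pure}
\bar\gamma(p)V_pg\approx\bar\gamma(p')V_{p'}g\qquad\text{and}\qquad V_{p_1p_2}g\approx\lambda V_{p_3p_4}g .
\end{equation}
\end{dfn}

\begin{prop}\label{extract}
For suitable $\gamma$ and $\lambda$, there is a pure function $G$ at scale $A$, lying in $z^{o(1)}\cS(D_1[A/T],\ldots,D_s[A/T])$, such that $\ip G{\bar\alpha}$ is large.
\end{prop}

We need some linear algebra. The clustering of eigenvalues below is a classical device; see \cite{PS}.

\begin{lm}\label{diag}
Let $\rho$ be a random unitary matrix of tame size, such that $\rho\rho'\approx\rho'\rho$ for an independent copy $\rho'$. Then there is a fixed orthonormal basis in which the off-diagonal part of $\rho$ is small in mean square.
\end{lm}
\begin{proof}
Let $X$ be $\rho+\rho^*$ or $i(\rho-\rho^*)$, with equal probabilities. Independent copies of $X$ also nearly commute. Let $Y,Y'$ be independent centred Gaussian Hermitian matrices with the same second moments as $X$. They have tame moments, and $YY'\approx Y'Y$.

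Let $o(Y,Y')$ be the largest distance from $Y'v$ to the line $\mathbb Cv$, over unit eigenvectors $v$ of $Y$. It suffices to show that $o(Y,Y')\approx0$. For then an eigenbasis of a typical $Y$ nearly diagonalises $Y'$, and hence $X$, which has the same second moments.

Put $Y_\theta=Y\cos\theta+Y'\sin\theta$. The pair $(Y_\theta,Y_{\theta+\pi/2})$ has the same law as $(Y,Y')$, so we may fix a typical pair and average over $\theta$. Let $\delta$ be small and at least $\|YY'-Y'Y\|$. Cluster the spectrum of $Y$ at the gaps exceeding $\sqrt\delta$. Make $Y$ constant on each cluster, and make $Y'$ block diagonal. This produces commuting Hermitian matrices within a small distance $\delta'$ of $Y$ and $Y'$. Regard their joint eigenvalues as points of $\R^2$.

For most $\theta$, any two of these points whose projections on the direction $\theta$ are within $2\delta'^{1/2}$ are themselves within $\delta'^{1/4}$. Up to $O(\delta'^{1/2})$, an eigenvector of $Y_\theta$ is spanned by joint eigenvectors whose projected eigenvalue is within $\delta'^{1/2}$ of its own. It is therefore nearly an eigenvector of $Y_{\theta+\pi/2}$.
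\end{proof}

\begin{proof}[Proof of Proposition \ref{extract}]
Let $I$ and $J$ be intervals, at scales $A$ and $B$, containing the supports of $\alpha$ and $\beta$. Put $F_b=1_IV_bF$, and define $\sF:L^2(J)\to L^2(I)$ by $\sF\beta'=\E_{b\in J}\beta'(b)F_b$. The $F_b$ are structured. The singular values $\sigma_1\ge\sigma_2\ge\cdots$ of $\sF$ satisfy $\sum\sigma_j^2\ll1$, and $\delta=\|\sF^*\bar\alpha\|_2/(2\|\alpha\|_2)$ is large.

By pigeonholing there is a tame $n$ with $\sigma_n\ge\delta/2$, $\sigma_{n+1}\le\delta$ and $\sigma_n-\sigma_{n+1}\gg\delta^3$. Let $\cE$ be the span of the first $n$ left singular vectors. The projection of $\bar\alpha$ on $\cE$ is large. Each unit vector of $\cE$ is a tame combination of the $F_b$.

Let $(a,a')$ be one of our two random pairs, each chosen with probability $1/2$, and put $\sF_a=V_a\sF$. In Hilbert--Schmidt norm,
\begin{equation}\label{HS}
\sF_a^*\sF_a\approx\sF^*\sF,\qquad\sF_a\sF_a^*\approx\sF_{a'}\sF_{a'}^* .
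\end{equation}
The first relation is \eqref{isom} for the pairs $F_b,F_{b'}$. For the second, the kernel of $\sF_a\sF_a^*$ at $(m,m')$ is
\[
1_I(am)1_I(am')\,\E_{b\in J}F(m\cdot ab)\bar F(m'\cdot ab).
\]
By Proposition \ref{typeI}, applied to $u\mapsto F(mu)\bar F(m'u)$, we may let $ab$ run over all integers of the interval $aJ$. The result changes by $O(1/z)$ in mean when $a$ is replaced by $a'$.

We use the gap after $\sigma_n$. By the first relation in \eqref{HS}, $V_a$ maps $\cE$ nearly isometrically onto the span of the first $n$ left singular vectors of $\sF_a$. By the second, this span is nearly the same for $a$ and $a'$. So there is a unitary map $\rho=\rho(a,a')$ of $\cE$ with $V_av\approx V_{a'}\rho v$ for unit vectors $v\in\cE$.

Let $(b,b')$ be an independent copy of $(a,a')$, with unitary map $\rho'$. The error in $V_bv\approx V_{b'}\rho'v$ is structured and independent of $a$. By \eqref{isom} it stays small after applying $V_a$. Using this remark twice,
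\[
V_aV_bv\approx V_{b'}V_a\rho'v\approx V_{b'}V_{a'}\rho\rho'v .
\]
By symmetry, $V_aV_bv\approx V_{a'}V_{b'}\rho'\rho v$. As $V_{a'b'}$ is nearly isometric on $\cE$, we get $\rho\rho'\approx\rho'\rho$.

Lemma \ref{diag} gives an orthonormal basis of $\cE$ whose elements satisfy $V_aG\approx\lambda(a,a')V_{a'}G$ with $|\lambda|=1$. One of them has large correlation with $\bar\alpha$. Define $\gamma(p)=\lambda(p,p')$ for a fixed typical $p'$.
\end{proof}

\section{Raising the scale}\label{secraise}
Fix $\gamma$ and $\lambda$ as in Proposition \ref{extract}. Call an integer \emph{good} if each of its prime factors is at most $R$ or divides $Q_0$.

\begin{lm}\label{good}
A character with good modulus, restricted to an interval at scale $y$, is structured.
\end{lm}
\begin{proof}
Let the modulus be $\prod p^{e_p}\le R^m$, with $m=O(1)$, and put $r_p=p^{\lceil e_p/m\rceil}$. If $p\le R$ then $r_p\le R^2$. If $p>R$ then $r_p=p$ divides some $D_j$. So we can group the primes into $O(1)$ blocks, in each of which $D=\prod r_p$ is at most $R^4$ or divides some $D_j$.

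The corresponding factor $\chi'$ of $\chi_0$ has modulus dividing $D^m$. The products of $n+\omega\cdot u$ over even and over odd $\omega\in\{0,1\}^m$ agree modulo $u_1\cdots u_m$. Hence $\chi'=\cD\chi'$ for the list of $m$ copies of $D[y/T]$. Likewise $n^{i\tau}=\cD(n^{i\tau})+O(|\tau|T^{-m'})$ for $m'$ copies of $[y/T]$, and we take $m'$ large. Apply Lemma \ref{closure}(i) and (iii).
\end{proof}

Say that a character $\chi$ \emph{matches} $\gamma$ if $|\E_{p\in\cP_0}\bar\gamma(p)\chi(p)|\ge9/10$. Let $K_0$ be a constant, depending only on $s$ and $\eta$, to be fixed in Section \ref{sectop}. If some matching character has good modulus, with modulus and $|\tau|$ at most $N^{K_0}$, fix one and call it $\chi$. Otherwise put $\chi=0$. At scale $y$, define
\[
\sM f(n)=\E_{h\in[y/z^2]}f(n+h),\qquad\Pi f=r\cdot\big(f-\varrho^{-1}\chi\,\sM(rf\bar\chi)\big).
\]
Thus $\Pi$ removes the component of $f$ that is locally proportional to $\chi$ on rough numbers. It is self-adjoint, with tame norm on $L^2$ and $L^\infty$. It preserves regularity, by Lemma \ref{good}. Since $r$ and $\chi$ are multiplicative, \eqref{comm} gives
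\begin{equation}\label{Picomm}
V_a\Pi f\approx\Pi V_af\qquad\text{for regular }f .
\end{equation}
In particular $\Pi$ preserves purity.

Let $\bP_y$ consist of the $D_j[y/T]$ and two copies of $[y/T]$. In this section $\|\cdot\|$ and $\cD$ refer to this list at the relevant scale. Call a structured function $G$ \emph{dual} if $|\ip fG|\le z^{o(1)}\|f\|$ for all $f$ at its scale. Put
\[
\Gamma f=\E_{p\in\cP_0}\gamma(p)U_pf,\qquad\text{so that}\qquad\ip{\Gamma f}g=\E_{p\in\cP_0}\gamma(p)\ip f{V_pg}.
\]
The function $\Gamma f$ need not be tame, but its dual function is well behaved.

\begin{lm}\label{labels}
If $f$ is tame, then $\cD\Gamma f$ is dual. If $f'$ is also tame and $f\approx f'$, then $\cD\Gamma f\approx\cD\Gamma f'$. If $f$ is regular and $a\ll R^2$ is a dilation, then $V_a\cD\Gamma f\approx\cD\Gamma V_af$.
\end{lm}
\begin{proof}
Expand $\cD\Gamma f(n)$ as an average over tuples $(p_\omega)_{\omega\ne\mathbf0}$. For distinct primes, the weight $\prod_\omega R1_{p_\omega\mid n+h^\omega-h^{\mathbf0}}$ has bounded mean over $h$, for each $n$. Any two of the forms $h^\omega-h^{\mathbf0}$ are independent modulo each $p\in\cP_0$. So a prime occurring $b\ge2$ times contributes $O(|\cP_0|^{1-b}R^{b-2})=O(R^{-1+o(1)})$. Tuples with a repetition are therefore negligible pointwise, and $\cD\Gamma f$ is tame.

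It is structured by Lemma \ref{closure}(iii), because $|\Gamma f|\le N^{o(1)}$. Also $\|\Gamma f\|^{2^k}=\ip{\Gamma f}{\cD\Gamma f}$ is tame, so $\cD\Gamma f$ is dual by \eqref{GCS}.

For distinct primes, the remaining weights have bounded mean when the argument of one factor is fixed. Changing one factor at a time, we bound the mean of $|\cD\Gamma f-\cD\Gamma f'|$ by $z^{o(1)}\|f-f'\|_2$ plus a small error. This gives the second claim.

The third follows from Lemma \ref{commute}, applied to each tuple of distinct primes. Indeed most $a$ are coprime to the tuple, and then $V_aU_{p_\omega}=U_{p_\omega}V_a$.
\end{proof}

\begin{prop}\label{raise}
For each fixed $j\ge0$, there is a pure dual function $G$ at scale $AR^j$ such that $\|\Pi G\|_2$ is large.
\end{prop}
\begin{proof}
For $j=0$ take $G$ from Proposition \ref{extract}. It is dual by Lemma \ref{closure}(iv). By \eqref{unif} we have $\Pi\bar\alpha\approx\bar\alpha$, so $\ip{\Pi G}{\bar\alpha}$ is large.

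Suppose $G$ is given at scale $y$. Put $g=\Pi\Pi G$, which is pure, and $g_-=\E_{p\in\cP_0}\bar\gamma(p)V_pg$. Then $V_pg\approx\gamma(p)g_-$. For any structured $G'$ at scale $y$, \eqref{isom} gives
\begin{equation}\label{updown}
\ip g{G'}\approx\E_p\ip{V_pg}{V_pG'}\approx\E_p\gamma(p)\ip{g_-}{V_pG'}=\ip{\Gamma g_-}{G'} .
\end{equation}
Take $G'=G$. The left-hand side is $\|\Pi G\|_2^2$ and $G$ is dual, so $\|\Gamma g_-\|$ is large. Now take $G'=\cD\Gamma g_-$. Then
\[
\ip{\Pi G}{\Pi G'}=\ip g{G'}\approx\|\Gamma g_-\|^{2^k},
\]
so $\|\Pi G'\|_2$ is large.

Put $G^+=\cD\Gamma g$, which is dual at scale $yR$. For a unimodular constant $\zeta$ we have $\cD(\zeta f)=\zeta\cD f$. So Lemma \ref{labels} transfers both relations \eqref{pure} from $g$ to $G^+$, and it gives $V_pG^+\approx\gamma(p)G'$. By \eqref{isom} and \eqref{Picomm},
\[
\|\Pi G^+\|_2\approx\|V_p\Pi G^+\|_2\approx\|\Pi G'\|_2,
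\]
which is large.
\end{proof}

\section{The top scale}\label{sectop}
Take $G$ from Proposition \ref{raise} at a scale $X$ exceeding a sufficiently large fixed power of $N$. The constants $l,K,K_1,K'$ below depend on $s$ and $\eta$, but not on $X$, $l_0$ or $K_0$. Put $g=\Pi\Pi G$. This function is pure and supported on rough numbers. As $G$ is dual, $\|g\|_{\bP_X}$ is large. By \eqref{mono}, the norm of $g$ for $k$ copies of the single direction $Q_0[X/(TQ_0z)]$ is large.

\subsection{Lowering the degree}
We first obtain a dense set of long dilations. This is the purpose of the second relation in \eqref{pure}.

\begin{lm}\label{chain}
Let $2\le l\le l_0$. There are a dilation $a$ and a fixed rough integer $a_0\asymp R^l$, with $a/a_0=1+O(1/z)$, such that $V_ag\approx\lambda(a)V_{a_0}g$ with $|\lambda(a)|=1$. Each value of $a$ has probability at most $z^{1+o(1)}/a_0$.
\end{lm}
\begin{proof}
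Choose $i_1,\ldots,i_l$ uniformly in $[0,z)$, then $p_j\in\cP_{i_j}$, and let $a=p_1\cdots p_l$. By \eqref{pure} we may replace $p_1,p_2$ by a random prime of $\cP_0$ and one of $\cP_{i_1+i_2}$, at the cost of a phase. The other primes do not enlarge the error, by \eqref{isom}. Combine the second new prime with $p_3$, and so on. At each step the pair of indices has bounded density in $[0,l_0z)^2$.

We arrive at $V_ag\approx\lambda V_{a_0}g$, where $a_0$ is a product of $l-1$ primes of $\cP_0$ and one of $\cP_i$, with $i=\sum_ji_j$. Given $i$, the integers $a$ and $a_0$ are independent. Fix a suitable $i$ of probability $\gg1/z$, and a typical $a_0$. Given $i$, each value of $a$ has probability $O(z(\log N)^l/R^l)$.
\end{proof}

\begin{lm}\label{lower}
Let $2\le m\le k$, let $Q$ be good, and let $Qz\le Z\le N^K$. Suppose the norm of $g$ for $m$ copies of $Q[X/Z]$ is large. Then so is its norm for $m-1$ copies of $Q'[X/Z']$, for some good $Q'$ and some $Z'$ with $Q'z\le Z'\le N^{K'}$.
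\end{lm}
\begin{proof}
Choose $l$ with $R^{l-1}\ge N^K$, and take $a,a_0$ from Lemma \ref{chain}. Put $g'=V_{a_0}g$, $Y=X/a_0$ and $H=Y/Z$. By \eqref{isom}, the norm of $g'$ for $m$ copies of $Q[H]$ is large. Let $n$ range over $[O(Y)]$, and let $h$ be the variables of the first $m-2$ directions. With $\omega\in\{0,1\}^{m-2}$, put
\[
u(y)=\prod_\omega\cC^{|\omega|}g'(n+h^\omega+Qy),\qquad u_a(y)=\prod_\omega\cC^{|\omega|}g(a(n+h^\omega)+Qy).
\]
The last two directions give a local $U^2$ norm of $u$. So for a large proportion of the pairs $(n,h)$ there is $\xi=\xi(n,h)$ such that
\begin{equation}\label{freq}
\E_{y\in[2H]}u(y)e(-\xi y)\quad\text{is large.}
\end{equation}
With $J=H/z$, it follows that $\E_{y\in[2H]}|\E_{j\in[J]}u(y+j)e(-\xi j)|^2$ is large. By \eqref{comm}, with inner variable $y$, and by Lemma \ref{chain},
\[
\E_{y\in[2a_0H]}u_a(y+aj)\bar u_a(y+aj')\approx\E_{y\in[2H]}u(y+j)\bar u(y+j')
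\]
in mean square over $a,n,h,j,j'$. Hence, for a large proportion of the $(n,h)$, the average $\E_a\E_{y\in[2a_0H]}\bar u_a(y)\phi_a(y)$ is large, where
\[
\phi_a(y)=\E_{j,j'\in[J]}u_a(y+a(j-j'))e(-\xi(j-j')).
\]
Note that
\begin{equation}\label{quasi}
\phi_a(y+aj)=e(\xi j)\phi_a(y)+O(z^{o(1)}|j|/J).
\end{equation}

The law of $a$ has tame density on an interval of length $\asymp a_0/z$. In the $(a,y)$-plane, the factor of $u_a(y)$ indexed by $\omega$ is invariant under translation by $(Q,-n-h^\omega)$. The multiples of this vector by $v\in[R]$ fit in our ranges, because $a_0\gg ZR$. So \eqref{GCS} applies. For a large proportion of the tuples $w=(a,v)$, with $a$ now uniform in its interval, the function
\[
\Phi(y)=\prod_\theta\cC^{|\theta|}\phi_{a_\theta}(y+t_\theta),\qquad a_\theta=a+Qv^\theta,
\]
has a large sum, relative to $a_0H$, on some interval of length $O(a_0H)$. Here $\theta$ runs over a cube of dimension $2^{m-2}$, and the $t_\theta$ are shifts. Put
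\[
M=\prod_\theta a_\theta,\qquad P(w)=\sum_\theta(-1)^{|\theta|}M/a_\theta,
\]
and choose $K_1$ so that $M$ and $|P(w)|$ are at most $N^{K_1}$. By \eqref{quasi}, $\Phi(y+Mj)$ is uniformly close to $e(\xi P(w)j)\Phi(y)$ for $|j|\le J/(Mz)$. Averaging over $j$ shows that
\begin{equation}\label{dioph}
\|\xi P(w)\|_{\R/\Z}\le N^{K_1+1}/H .
\end{equation}

Now $P/M$ is an iterated difference of $1/a$. So $P$ is a fixed nonzero integer polynomial in $a$ and $Qv$. It vanishes with probability $O(1/R)$, and the same holds modulo any prime $p>R$ not dividing $Q$. A nonzero value has $O(1)$ such prime factors. Hence for most pairs $(w,w')$ both values are nonzero and $q=\gcd(P(w),P(w'))$ is good.

By Cauchy--Schwarz we can fix such a pair for which \eqref{dioph} holds at both $w$ and $w'$, for a large proportion of the $(n,h)$. For those $(n,h)$ we have $\|\xi q\|_{\R/\Z}\ll N^{2K_1+1}/H$. Put $H'=H/N^{2K_1+2}$. Then \eqref{freq} shows that $\E_{y\in[2H]}|\E_{j\in[H']}u(y+qj)|^2$ is large.

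Average over $n$ and $h$. The norm of $g'$ for the list consisting of $Qq[H']$ and $m-2$ copies of $Q[H]$ is therefore large. By \eqref{mono} we may make every direction $Qq[H']$. By Lemma \ref{chain} and \eqref{isom} we may return to $g$, with $Q'=Qq$ and $Z'=ZN^{2K_1+2}$.
\end{proof}

\subsection{Identifying the character}
Apply Lemma \ref{lower} $k-1$ times. Fix $l_0$ to be the largest $l$ used, and $K_0$ to exceed the last $K'$ by $1$. We obtain a good $q$, and $H=X/Z$ with $qz\le Z\le N^{K_0-1}$, such that $n\mapsto\E_{h\in q[H]}g(n+h)$ has large $L^2$ norm. For $u\in\Z/q\Z$ and real $v>0$, put
\[
\Theta(u,v)=\frac1{2H}\sum_{n\equiv u\ (q),\ |n-v|\le qH}g(n).
\]
This changes by a small amount when $v$ changes by $O(qH/z)$. At that precision the points $(m\bmod q,m)$ are equidistributed. So \eqref{comm} and \eqref{pure} give
\begin{equation}\label{inv}
\bar\gamma(p)\Theta(pu,pv)\approx\bar\gamma(p')\Theta(p'u,p'v)
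\end{equation}
in mean square over $u$, over $v\asymp X/R$, and over $p,p'\in\cP_0$. The classes $u$ not coprime to $q$ carry a small part of the mass of $\Theta$, because $g$ is supported on rough numbers.

For a character $\chi'(n)=\chi_0'(n)n^{i\tau}$ modulo $q$, put
\[
\widehat\Theta(\chi')=\frac1q\sum_u\int_0^\infty\Theta(u,v)\bar\chi_0'(u)v^{-i\tau}\frac{dv}v .
\]
By Plancherel's theorem, $\sum_{\chi'_0}\int|\widehat\Theta|^2d\tau$ is large. The range $|\tau|>zX/(qH)$ contributes a small amount, by the slow variation of $\Theta$. So do the characters that do not match $\gamma$, by \eqref{inv}. Thus the matching characters with $|\tau|\le zX/(qH)$ contribute a large amount. In particular one exists, so our character $\chi(n)=\chi_0(n)n^{i\tau_0}$ is not zero.

If $\chi'$ matches $\gamma$, then $|\E_{p\in\cP_0}\chi'(p)\bar\chi(p)|\ge1/2$. By \eqref{PNT}, this forces $\chi_0'\bar\chi_0$ to be principal and $|\tau-\tau_0|\ll z$. So only one $\chi_0'$, and an interval of $\tau$ of length $O(z)$, remain.

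For these, $\chi'_0$ and $\chi_0$ agree on all rough numbers outside a set of density $O(\log N/z)$. Carrying out the integration in $\widehat\Theta$ gives
\[
\widehat\Theta(\chi')=\ip g{\chi W}+O(z^{-1+o(1)}),\qquad
W(n)=\frac{Xn^{-i\tau_0}}{2qH}\int_{n-qH}^{n+qH}v^{i\tau-1}dv .
\]
Here $W\ll1$ and $W'\ll z/X$ for $n\asymp X$. So $W$ varies by $O(1/z)$ on the windows of $\sM$, and \eqref{fund} gives $\Pi(\chi W)\ll z^{-1+o(1)}$ there. Therefore
\[
\ip g{\chi W}=\ip{\Pi G}{\Pi(\chi W)}\ll z^{-1+o(1)} .
\]
The matching characters thus contribute $O(z\cdot z^{-2+o(1)})$, which is small. This contradiction proves Proposition \ref{typeII}, and with it Theorems \ref{main} and \ref{prim}. \qed

\section{Application to the least prime point}
We close with a higher-dimensional form of Linnik's theorem.

\begin{cor}
Let $\Psi:\Z^d\to\Z^t$ be an admissible system whose coefficients, including the constant ones, lie in $[0,L]$. For every $\eps>0$ there is a vector $n$ of positive integers, of size $O_{d,t,\eps}(L^{7+\eps})$, such that $\psi_1(n),\ldots,\psi_t(n)$ are all prime. If the forms are primitive, the exponent $7$ may be replaced by $5$.
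\end{cor}
\begin{proof}
Let $N$ be a large constant times $L^{7+\eps}$. Apply Theorem \ref{main} to $K=[N,3N]^d$, with $(3d+1)L$ in place of $L$. By Lemma \ref{local}, the weighted count is $\gg N^d$. There are $O(\sqrt{LN})$ proper prime powers in range, and each form takes each of them $O(N^{d-1})$ times, so their contribution is negligible. For primitive forms, argue in the same way with Theorem \ref{prim} and $K=[N/2,N]^d$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{B} P.-Y. Bienvenu, \emph{A higher-dimensional Siegel--Walfisz theorem}, Acta Arith. 179 (2017).
\bibitem{CT} T. W. Ching and K. M. Tsang, \emph{Small prime solutions to linear equations in three variables}, Acta Arith. 178 (2017), 57--76.
\bibitem{GT} B. Green and T. Tao, \emph{Linear equations in primes}, Ann. of Math. 171 (2010).
\bibitem{MN} B. Green and T. Tao, \emph{The M\"obius function is strongly orthogonal to nilsequences}, Ann. of Math. 175 (2012).
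\bibitem{GTZ} B. Green, T. Tao and T. Ziegler, \emph{An inverse theorem for the Gowers $U^{s+1}[N]$-norm}, Ann. of Math. 176 (2012).
\bibitem{GrT} L. Grimmelt and J. Ter\"av\"ainen, \emph{Random linear configurations in dense sets and primes}, arXiv:2607.28091.
\bibitem{HB} D. R. Heath-Brown, \emph{Prime numbers in short intervals and a generalized Vaughan identity}, Canad. J. Math. 34 (1982).
\bibitem{Leng} J. Leng, \emph{Efficient equidistribution of nilsequences}, arXiv:2312.10772.
\bibitem{Liu} B. Liu, \emph{On a complete written proof of the Generalized Riemann Hypothesis for Dirichlet $L$-functions}, arXiv:2611.38136.
\bibitem{Ma} F. Manners, \emph{True complexity and iterated Cauchy--Schwarz}, arXiv:2109.05731.
\bibitem{MPPTW} K. Matom\"aki, M. Pandey, J. Pliego, J. Ter\"av\"ainen and M. Wang, \emph{Higher order uniformity of the primes and cancellation of the M\"obius function in shorter intervals}, arXiv:2610.09567.
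\bibitem{MRSTT} K. Matom\"aki, M. Radziwi\l\l, X. Shao, T. Tao and J. Ter\"av\"ainen, \emph{Higher uniformity of arithmetic functions in short intervals II. Almost all intervals}, arXiv:2411.05770.
\bibitem{MSTT} K. Matom\"aki, X. Shao, T. Tao and J. Ter\"av\"ainen, \emph{Higher uniformity of arithmetic functions in short intervals I. All intervals}, arXiv:2204.03754.
\bibitem{OAI} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$}, preprint, 30 September 2026, \texttt{github.com/openai/math}.
\bibitem{PS} C. Pearcy and A. Shields, \emph{Almost commuting matrices}, J. Funct. Anal. 33 (1979).
\bibitem{PP} S. Peluse and S. Prendiville, \emph{Quantitative bounds in the nonlinear Roth theorem}, Invent. Math. 238 (2024).
\bibitem{ST} X. Shao and J. Ter\"av\"ainen, \emph{The Bombieri--Vinogradov theorem for nilsequences}, Discrete Anal. 2021, Paper 21.
\bibitem{TT} T. Tao and J. Ter\"av\"ainen, \emph{Quantitative bounds for Gowers uniformity of the M\"obius and von Mangoldt functions}, J. Eur. Math. Soc. 27 (2025).
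\bibitem{TZ} T. Tao and T. Ziegler, \emph{Concatenation theorems for anti-Gowers-uniform functions and Host--Kra characteristic factors}, Discrete Anal. 2016, Paper 13.
\bibitem{W} M. N. Walsh, \emph{Local uniformity through larger scales}, arXiv:2102.05564.
\end{thebibliography}
\end{document}
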